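\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{corollaryalpha}[theoremalpha]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\scl}{scl}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Var}{Var}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Qc}{\mathcal Q}
\newcommand{\fm}{\mathfrak m}
\newcommand{\sfc}{\mathsf c}
\newcommand{\sfL}{\mathsf L}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title[Random rigidity for hyperbolic groups]{First return maps and random rigidity of stable commutator length for hyperbolic groups}
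\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{20F67, 20F65, 37D40, 57M07, 60B15}
\keywords{Stable commutator length, hyperbolic groups, Patterson--Sullivan measures, first return maps, random geodesics}

\begin{abstract}
We prove that in a non-elementary hyperbolic group, a random element of length about $n$ in the commutator subgroup has stable commutator length $(h/6+o(1))\,n/\log n$, where $h$ is the exponential growth rate. Length may be measured in any left-invariant hyperbolic metric quasi-isometric to a word metric, and the exceptional probability is at most $e^{-n^c}$. This establishes the random rigidity law conjectured by Calegari and Walker for hyperbolic groups and for closed hyperbolic manifolds. It also extends the law to variable negative curvature and to symmetric random walks. The main tool is the group-valued cocycle of a first return map for the Bowen--Margulis current.
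\end{abstract}

\maketitle

\section{Introduction}

The \emph{stable commutator length} of an element $g$ in the commutator subgroup of a group $\Gamma$ is $\scl(g)=\lim_m \cl(g^m)/m$, where $\cl$ denotes the least number of commutators needed to write an element. It measures the genus of surfaces bounding a loop, and Bavard \cite{Bav} showed that it is dual to the defect of quasimorphisms; see \cite{Cal}. Calegari--Maher \cite{CM} proved that a random element of length $n$ in the commutator subgroup of a hyperbolic group has stable commutator length between two constant multiples of $n/\log n$. Calegari--Walker \cite{CW} found the constant for random reduced words in a free group of rank $k$: it is $\log(2k-1)/6$.

In the appendix of \cite{CW} they conjectured that this \emph{random rigidity} holds in two further settings. For a word metric on a hyperbolic group, $\log(2k-1)$ should be replaced by the exponential growth rate. For null-homologous closed geodesics in a closed hyperbolic manifold $M$, it should be replaced by $\dim M-1$. The length of a random geodesic could then be read from the bounded cohomology of $\pi_1(M)$. In this paper we prove a statement that covers both settings.

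Throughout, $\Gamma$ is a non-elementary hyperbolic group, possibly with torsion, and $e$ is its identity. Let $\Dc_\Gamma$ be the set of left-invariant Gromov hyperbolic metrics on $\Gamma$ that are quasi-isometric to a word metric via the identity. Given $d\in\Dc_\Gamma$, we write
\[
|g|=d(e,g),\qquad S_n=\{g: n\leqslant |g|<n+1\},\qquad h=\lim_{r\to\infty}\frac1r\log\#\{g:|g|\leqslant r\}.
\]

\subsection{Random rigidity for hyperbolic groups}

Our main result bounds the number of elements that violate the expected law.

\begin{theoremalpha}\label{thm:main}
Let $d\in\Dc_\Gamma$. For every $\ep>0$ there is $c>0$ such that, for all large $n$,
\[
\#\left\{g\in S_n\cap[\Gamma,\Gamma]:\ \left|\scl(g)\frac{\log n}{n}-\frac h6\right|>\ep\right\}\leqslant e^{hn-n^c}.
\]
\end{theoremalpha}

The saving $e^{-n^c}$ allows us to condition on any event of polynomially small probability. We say that random variables $X_n$ \emph{converge rapidly} to $x$ if for every $\ep>0$ there is $c>0$ with $\mathbb P(|X_n-x|>\ep)\leqslant e^{-n^c}$ for all large $n$. This is stronger than the superpolynomial decay asked for in \cite{CW}.

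\begin{corollaryalpha}\label{cor:groups}
For every $d\in\Dc_\Gamma$ there is $W>0$ with the following property. If $g_n$ is uniformly distributed on $\{g\in[\Gamma,\Gamma]: n-W\leqslant|g|\leqslant n\}$, or on $\{g\in[\Gamma,\Gamma]:|g|\leqslant n\}$, then $\scl(g_n)\log n/n$ converges rapidly to $h/6$. For a word metric one can take $W=1$.
\end{corollaryalpha}

For word metrics we use two consecutive radii because a single sphere can miss $[\Gamma,\Gamma]$, as odd spheres do in a free group. By Theorem \ref{thm:main}, the conclusion also holds along any sequence of single spheres in which $[\Gamma,\Gamma]$ has density at least a fixed negative power of $n$.

\subsection{Closed geodesics and random walks}

For orbit metrics we obtain the geometric form of the conjecture, without assuming that the curvature is constant.

\begin{corollaryalpha}\label{cor:geodesics}
Let $M$ be a closed negatively curved Riemannian manifold with volume entropy $h$, and fix $\delta>0$. Let $\gamma_n$ be uniformly distributed among the null-homologous closed geodesics with length in $[n-\delta,n+\delta]$. Then $\scl(\gamma_n)\log n/n$ converges rapidly to $h/6$. If $M$ is hyperbolic, the limit is $(\dim M-1)/6$.
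\end{corollaryalpha}

For Green metrics we obtain the following.

\begin{corollaryalpha}\label{cor:walks}
Let $(w_n)$ be the random walk driven by a symmetric probability measure $\mu$ whose support is finite and generates $\Gamma$, and let $h_\mu$ be its asymptotic entropy. Along even $n$, and conditionally on $w_n\in[\Gamma,\Gamma]$, the quantity $\scl(w_n)\log n/n$ converges rapidly to $h_\mu/6$.
\end{corollaryalpha}

To our knowledge, the bounds of \cite{CM} were the best available for general hyperbolic groups, and the existence of a limiting constant was open even for closed surface groups.

\subsection{Comments on the proof of Theorem \ref{thm:main}}

The upper bound rests on the method that Reyes--Wang \cite{RW} use to prove exact dimensionality of Patterson--Sullivan measures. They induce the Bowen--Margulis--Sullivan flow on a compact set and record the group element $\sfc_k$ joining a visit to the $k$-th next one. They then apply Kingman's theorem and the shadow lemma to this cocycle. A related construction appears in \cite{EPS}.

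For us, these two tools show that $\sfc_k$ has about $e^{h\kappa k}$ typical values, where $\kappa$ is the drift of the cocycle. A trajectory with $N$ returns can therefore equidistribute among \emph{pairs} of consecutive values of $\sfc_k$ as long as $2h\kappa k<\log N$. We use such pairs as the sides of tripods. About $N/3k$ tripods fill the trajectory, and each costs $1/4$ in stable commutator length. This gives the constant $h/6$.

Filling by tripods is the idea of Calegari--Walker. Their construction uses the Markov property and the symmetry of reduced words in a tree. We recover both from the choice of the set on which we induce. After attaching independent random labels to the elements of $\Gamma$, we find a section that is invariant under time reversal, and on which the two endpoints of a geodesic are almost independent. No coding or mixing theorem is needed. Polynomial error terms come from a doubling argument for variances, of a kind that goes back to Ibragimov \cite{Ibr}.

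For the lower bound we first cut a surface bounding a power of $g$ into hexagons, glued along strips where the geodesic of $g$ follows a translate of its reverse. The errors are summable thanks to a form of exponential convergence of geodesics. This step is inspired by Mineyev's flow space \cite{Min} and its use by Calegari--Fujiwara \cite{CF}. We then bound the average length of a strip by counting \emph{combs}, as in \cite{CW}. The count is arranged so that it applies to coarse matches, including overlapping ones.

\subsection{Structure of the paper}

Section \ref{sec:prelim} collects the background. Section \ref{sec:return} constructs the first return system and proves equidistribution for its cocycle. In Section \ref{sec:upper} we prove a filling criterion valid in any group, Theorem \ref{thm:framework}, and deduce the upper bound. Section \ref{sec:lower} contains the lower bound and completes the proof of Theorem \ref{thm:main}. The corollaries are proved in Section \ref{sec:cor}.

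\section{Preliminaries}\label{sec:prelim}

Fix $d\in\Dc_\Gamma$. The letters $C,c$ denote positive constants that may change from line to line. They may depend on $(\Gamma,d)$ and on a fixed small parameter $\ep$ or $\delta$. In contrast, the constants implicit in $O(\ep)$ and $O(\delta)$ are absolute. We write $\|\cdot\|$ for the total variation norm of a signed measure, normalized to be the $\ell^1$ norm on a countable set.

\subsection{Hyperbolic metrics}

We denote the Gromov product based at $z$, extended to $\Gamma\cup\partial\Gamma$, by $(\cdot|\cdot)_z$. We equip $\partial\Gamma$ with a visual metric comparable to $e^{-a(\xi|\eta)_e}$ for some $a>0$. The space of ordered pairs of distinct boundary points is $\partial^2\Gamma$.

The metric $d$ is roughly geodesic \cite{BHM2}. That is, there is $C_0$ such that any two distinct points of $\Gamma\cup\partial\Gamma$ are joined by a \emph{rough geodesic}: a sequence $(p_i)$ in $\Gamma$, indexed by an interval of integers, with
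\[
\big|d(p_i,p_j)-|i-j|\big|\leqslant C_0 .
\]
After enlarging $C_0$, we fix for each $n\geqslant1$ and $g\in S_n$ a rough geodesic $p_0=e,\dots,p_n=g$. The \emph{increment} of $g$ over an integer interval $I=[i,j]\subset[0,n]$ is $p_i^{-1}p_j$, and we write $|I|=j-i$.

We use thinness of triangles and the Morse lemma freely. In particular, $(\xi|\eta)_z$ is within a constant of the distance from $z$ to a rough geodesic joining $\xi$ and $\eta$. Also, rough geodesics with nearby endpoints stay synchronously close.

In Section \ref{sec:lower} we need an auxiliary \emph{strongly hyperbolic} metric. By \cite[Theorem 6.1]{NS}, a suitable multiple $d_0\in\Dc_\Gamma$ of a Green metric has a Gromov product $\langle\cdot|\cdot\rangle$ satisfying
\begin{equation}\label{eq:strong}
e^{-\langle w|y\rangle_x}\leqslant e^{-\langle w|y'\rangle_x}+e^{-\langle y|y'\rangle_x}\qquad\text{for all }x,y,y',w\in\Gamma .
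\end{equation}

\subsection{Patterson--Sullivan measures}

The following facts are due to Coornaert \cite{Coo}; see \cite{BHM2} for metrics in $\Dc_\Gamma$. For all $r\geqslant0$,
\begin{equation}\label{eq:growth}
C^{-1}e^{hr}\leqslant\#\{g:|g|\leqslant r\}\leqslant Ce^{hr}.
\end{equation}
There is an atomless $h$-quasi-conformal probability measure $\nu$ on $\partial\Gamma$. For every sufficiently large $r$, the shadows $O_r(g)=\{\eta:(\eta|g)_e\geqslant|g|-r\}$ satisfy
\begin{equation}\label{eq:shadow}
C_r^{-1}e^{-h|g|}\leqslant\nu(O_r(g))\leqslant C_re^{-h|g|}.
\end{equation}
The family $\{O_r(g)\}_{g\in S_n}$ has multiplicity bounded independently of $n$.

By quasi-conformality, all $\Gamma$-translates of the measure $e^{2h(\xi|\eta)_e}\,d\nu(\xi)\,d\nu(\eta)$ on $\partial^2\Gamma$ are uniformly comparable to it. Their supremum is the \emph{Bowen--Margulis current} $\sfL$ (cf.\ \cite{Fur}). It is invariant under $\Gamma$ and under the flip $(\xi,\eta)\mapsto(\eta,\xi)$, and
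\begin{equation}\label{eq:current}
C^{-1}e^{2h(\xi|\eta)_e}\leqslant\frac{d\sfL}{d(\nu\otimes\nu)}(\xi,\eta)\leqslant Ce^{2h(\xi|\eta)_e}.
\end{equation}

We fix $R_0$ large enough that the following hold.
\begin{itemize}
\item $(\xi|\eta)_z\leqslant R_0$ whenever $z$ lies on a rough geodesic from $\xi$ to $\eta$.
\item $\nu\{\xi:(\xi|\eta)_e>R_0\}\leqslant 1/4$ for every $\eta\in\partial\Gamma$.
\item There is a Borel map $\zeta:\partial\Gamma\to\partial\Gamma$ with $(\zeta(\eta)|\eta)_e\leqslant R_0$ for every $\eta$.
\end{itemize}

\subsection{Quasimorphisms}

The \emph{defect} of a function $\psi:\Gamma\to\R$ is
\[
D(\psi)=\sup_{x,y}|\psi(xy)-\psi(x)-\psi(y)|,
\]
and $\psi$ is \emph{odd} if $\psi(x^{-1})=-\psi(x)$. On $[\Gamma,\Gamma]$, stable commutator length is one quarter of the stabilized $\ell^1$ filling norm in the bar complex (\cite{Bav}, \cite[Lemma 2.69]{Cal}). By the Hahn--Banach theorem, this reads
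\begin{equation}\label{eq:bavard}
\scl(g)=\frac14\lim_{m\to\infty}\frac1m\sup\{\psi(g^m):D(\psi)\leqslant1\}\qquad\text{for }g\in[\Gamma,\Gamma].
\end{equation}
Here $\psi$ is not required to be homogeneous.

Fix finitely many elements of $\Gamma$ representing a basis of $H_1(\Gamma;\R)$. Let $\Qc$ be the set of odd functions of defect at most $1$ that vanish on these elements, and put
\[
F(g)=\sup_{\psi\in\Qc}|\psi(g)|\qquad\text{for }g\in\Gamma .
\]

\begin{lemma}\label{lem:F}
For all $g,g'\in\Gamma$ we have $F(gg')\leqslant F(g)+F(g')+1$ and $F(g)\leqslant C(1+|g|)$. If $g\in[\Gamma,\Gamma]$, then $\scl(g)\leqslant (F(g)+1)/4$.
\end{lemma}

\begin{proof}
The first inequality is immediate, and $F\leqslant3$ on commutators. Each generator $s$ has a positive power $s^q$ that is a product of commutators and powers of the chosen basis elements. Since $|\psi(s^q)-q\psi(s)|\leqslant q$, we get $F(s)<\infty$, and the second inequality follows.

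If $D(\psi)\leqslant1$, the odd part of $\psi$ has defect at most $1$ and differs from $\psi$ by at most $1$. Subtracting a homomorphism puts it in $\Qc$ without changing its values on $[\Gamma,\Gamma]$. So the supremum in \eqref{eq:bavard} is at most $F(g^m)+1\leqslant m(F(g)+1)$.
\end{proof}

\section{First return maps and induced cocycles}\label{sec:return}

Fix a small $\ep>0$. In this section we build a first return system and a $\Gamma$-valued cocycle on the pattern of \cite[Section 3]{RW}. Only the order of the returns matters, so we do not parametrize the flow.

\subsection{A section with almost independent endpoints}

Choose a flip-invariant Lipschitz function $\omega:\partial\Gamma\times\partial\Gamma\to[0,1/2]$ that vanishes near the diagonal and is bounded away from $0$ on $\{(\xi|\eta)_e\leqslant R_0\}$. We require the probability measure $\lambda=\omega\sfL/\int\omega\,d\sfL$ to satisfy
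\begin{equation}\label{eq:lambda}
\|\lambda-\nu\otimes\nu\|\leqslant\ep .
\end{equation}
To obtain $\omega$, approximate $d(\nu\otimes\nu)/d\sfL$ in $L^1(\sfL)$ by a non-negative Lipschitz function with compact support in $\partial^2\Gamma$. Then add a small bump function, symmetrize and rescale. By \eqref{eq:current},
\begin{equation}\label{eq:lambdabounds}
\lambda\leqslant C\,\nu\otimes\nu,\qquad\text{and}\qquad\lambda\geqslant C^{-1}\nu\otimes\nu\ \text{ on }\{(\xi|\eta)_e\leqslant R_0\}.
\end{equation}
In particular, both marginals of $\lambda$ are comparable to $\nu$.

Let $R_1\geqslant R_0$ bound $(\xi|\eta)_e$ on the support of $\omega$. The \emph{tube} of $(\xi,\eta)$ is the set $\{z\in\Gamma:(\xi|\eta)_z\leqslant R_1\}$. It lies in a bounded neighborhood of any rough geodesic from $\xi$ to $\eta$. Hence, for $R$ large, two points of the tube at distance greater than $R$ are unambiguously ordered in the direction from $\xi$ to $\eta$. This order is $\Gamma$-equivariant and is reversed by the flip. There is a constant $C_*$, independent of $R$, such that
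\begin{equation}\label{eq:aligned}
d(z,z'')\geqslant d(z,z')+d(z',z'')-C_*\quad\text{and}\quad(\eta|z')_z\geqslant d(z,z')-C_*
\end{equation}
whenever $z<z'<z''$. We fix such an $R\geqslant C_*+1$. We also write $O(g)=O_r(g)$ for a fixed $r\geqslant C_*$ to which \eqref{eq:shadow} applies.

The group $\Gamma$ acts on $\partial^2\Gamma\times[0,1]^\Gamma$ by $\gamma(\xi,\eta,u)=(\gamma\xi,\gamma\eta,(u_{\gamma^{-1}z})_z)$. It preserves the product of $\sfL$ with Lebesgue measure. Our section is
\[
K=\{(\xi,\eta,u):\ u_e<\omega(\xi,\eta),\ \text{ and } u_z>1/2\text{ whenever }0<|z|\leqslant R\}.
\]
Let $\fm$ be the normalized restriction of the invariant measure to $K$. Expectations in this section refer to $\fm$. Under $\fm$, the pair $(\xi,\eta)$ has law $\lambda$. The labels $u_z$ with $|z|>R$ are uniform, independent of each other, and independent of $(\xi,\eta)$.

A \emph{return} of $v=(\xi,\eta,u)$ is an element $z\in\Gamma$ with $z^{-1}v\in K$. Returns lie in the tube of $(\xi,\eta)$. Distinct returns are more than $R$ apart, because $\omega\leqslant1/2$. For $v\in K$ we list the returns in order,
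\[
\cdots<\sfc_{-1}(v)<\sfc_0(v)=e<\sfc_1(v)<\cdots,
\]
and define the \emph{first return map} by $\Phi(v)=\sfc_1(v)^{-1}v$. By \eqref{eq:aligned}, $|\sfc_{t+1}|\geqslant|\sfc_t|+1$ for $t\geqslant0$.

\begin{lemma}\label{lem:basic}
Almost surely $\sfc_t$ is defined for every $t\in\Z$, and the following hold.
\begin{enumerate}
\item $\Phi$ is invertible and preserves $\fm$, and $\sfc_{s+t}=\sfc_s\cdot(\sfc_t\circ\Phi^s)$.
\item The elements $\sfc_t$, $\sfc_{-t}$ and $\sfc_t^{-1}$ have the same law.
\item There are $\theta,C,C_1>0$ such that $\E e^{\theta|\sfc_t|}\leqslant C^t$ and $\fm(|\sfc_t|>C_1t)\leqslant e^{-t}$ for all $t\geqslant1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Condition on $(\xi,\eta)$. On a rough geodesic from $\xi$ to $\eta$, choose points $z_1,z_2,\dots$ ahead of $e$ with $|z_i|\leqslant Ci$, such that the $R$-balls around $e,z_1,z_2,\dots$ are disjoint. These points are returns independently, each with probability at least $c$. So $|\sfc_t|$ is dominated by a constant times a sum of $t$ independent geometric variables. This proves (3), and shows that there are infinitely many forward returns. The same argument applies backwards.

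The map $\Phi$ is thus a bijection of a conull subset of $K$, given piecewise by elements of $\Gamma$. This gives (1). The flip preserves $\fm$ and exchanges $\sfc_t$ with $\sfc_{-t}$, and $\sfc_{-t}\circ\Phi^t=\sfc_t^{-1}$. This gives (2).
\end{proof}

\subsection{Separating the past from the future}

Apart from a few initial terms, the forward returns do not depend on $\xi$.

\begin{lemma}\label{lem:coupling}
There are random sequences $Y^\pm=(Y^\pm_t)_{t\geqslant1}$ in $\Gamma$ defined on $(K,\fm)$, a Borel family $(P_\eta)_{\eta\in\partial\Gamma}$ of laws of sequences, and a function $D\in L^2(\fm)$ with the following properties.
\begin{enumerate}
\item Given $(\xi,\eta)$, the sequences $Y^-$ and $Y^+$ are independent, with laws $P_\xi$ and $P_\eta$.
\item The sequences $(\sfc_t)_{t\geqslant1}$ and $Y^+$ coincide after at most $D$ initial terms are deleted from each. The same holds for $(\sfc_{-t})_{t\geqslant1}$ and $Y^-$.
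\end{enumerate}
\end{lemma}

\begin{proof}
Fix a large $R'$. Let $Y^+$ list, in order, the returns $z$ of $(\zeta(\eta),\eta,u)$ with $(z|\eta)_e\geqslant R'$. Define $Y^-$ in the same way with $\xi$ in place of $\eta$. The sequence $Y^+$ depends only on $\eta$ and on the labels $u_z$ with $(z|\eta)_e\geqslant R'-R-C$. If $R'$ is large and $(\xi|\eta)_e\leqslant R_1$, this set of indices is disjoint from the corresponding set for $\xi$, and from the $R$-ball around $e$. This proves (1).

Both $Y^+$ and $(\sfc_t)_{t\geqslant1}$ lie in a bounded neighborhood of a rough geodesic ray from $e$ to $\eta$. For $z$ in this neighborhood we have $(\xi|\zeta(\eta))_z\geqslant|z|-C$, and so
\[
\big|\omega(z^{-1}\xi,z^{-1}\eta)-\omega(z^{-1}\zeta(\eta),z^{-1}\eta)\big|\leqslant Ce^{-a|z|}.
\]
If $|z|$ is large and $z$ belongs to only one of the two sequences, then $u_z$ lies between these two values of $\omega$. The neighborhood meets each $S_n$ in boundedly many points. Hence, outside an event of probability $Ce^{-ar}$, the two sequences have the same terms with $|z|>r$. In both sequences $|z|$ increases by at least $1$ at each step. The same reasoning applies to $Y^-$, so (2) holds for a function $D$ with an exponential tail.
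\end{proof}

Choosing the number of returns at random absorbs the shift of indices.

\begin{lemma}\label{lem:indep}
Let $k,k'$ be uniform on $\Kc=\{k_0,\dots,k_0+\lfloor\sqrt{k_0}\rfloor\}$, independent of each other and of $v\in K$. Let $\mu$ be the law of $\sfc_k$ and $\pi$ the law of $(\sfc_{-k},\sfc_{k'})$. Then $\mu$ is symmetric, and $\|\pi-\mu\otimes\mu\|\leqslant3\ep+o(1)$ as $k_0\to\infty$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:basic}(2), $\mu$ is symmetric and both marginals of $\pi$ equal $\mu$. Translating the uniform law on $\Kc$ by at most $D$ changes it by at most $2D/\#\Kc$. By Lemma \ref{lem:coupling}(2) and dominated convergence, $\pi$ is therefore within $o(1)$ of the law of $(Y^-_k,Y^+_{k'})$.

By Lemma \ref{lem:coupling}(1), the latter law has the form $\int Q_\xi\otimes Q_\eta\,d\lambda$. By \eqref{eq:lambda}, it is within $\ep$ of $Q\otimes Q$, where $Q=\int Q_\eta\,d\nu$. Taking marginals gives $\|\mu-Q\|\leqslant\ep+o(1)$, and the lemma follows.
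\end{proof}

The next lemma gives a power saving for Birkhoff sums.

\begin{lemma}\label{lem:variance}
There are $c_0\in(0,1)$ and $C$ with the following property. Let $f:K\to[0,1]$ be a function of $(\sfc_1,\dots,\sfc_w)$, where $w\geqslant1$. Put $\Sigma_B=\sum_{t=0}^{B-1}f\circ\Phi^t$, and let $\sigma(B)$ be its standard deviation. Then
\[
\sigma(N)\leqslant C(N/B)^{1-c_0}\big(\|\Sigma_B\|_{L^2}+w\big)\qquad\text{for all }N\geqslant B\geqslant1 .
\]
\end{lemma}

\begin{proof}
Put $X=\Sigma_B$ and $X'=\Sigma_B\circ\Phi^{-B}$. Each is a sum of values of $f$ on $B$ consecutive windows of the sequence of returns. Let $X_+$ be the corresponding sum over the first $B$ windows of $Y^+$. Let $X_-$ be the sum over the first $B$ windows of $Y^-$, each read backwards. By Lemma \ref{lem:coupling}(2),
\begin{equation}\label{eq:XX}
\|X-X_+\|_{L^2}+\|X'-X_-\|_{L^2}\leqslant Cw .
\end{equation}

We claim that $\Var(X_+)\leqslant C\Var(X_+-X_-)$. The conditional expectations of $X_+$ and $X_-$ given $(\xi,\eta)$ have the form $f_+(\eta)$ and $f_-(\xi)$. Conditional independence gives
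\[
\Var(X_+-X_-)\geqslant\E\Var(X_+\mid\xi,\eta)+\Var_\lambda\big(f_+(\eta)-f_-(\xi)\big).
\]
So it suffices to bound $\Var_\lambda f_+(\eta)$ by a multiple of the last term. After adding a constant to $f_-$, we may assume that $f_+(\eta)-f_-(\xi)$ has mean zero. For any $\eta,\eta'$, the set of $\xi$ with $(\xi|\eta)_e\leqslant R_0$ and $(\xi|\eta')_e\leqslant R_0$ has $\nu$-measure at least $1/2$. Average the inequality
\[
(f_+(\eta)-f_+(\eta'))^2\leqslant2(f_+(\eta)-f_-(\xi))^2+2(f_+(\eta')-f_-(\xi))^2
\]
over this set, and integrate over $\eta,\eta'$ with respect to $\nu\otimes\nu$. By \eqref{eq:lambdabounds},
\[
\Var_\lambda f_+(\eta)\leqslant C\Var_\nu f_+\leqslant C\int(f_+(\eta)-f_-(\xi))^2\,d\lambda ,
\]
which proves the claim.

By the claim and \eqref{eq:XX}, the standard deviation of $X-X'$ is at least $c\,\sigma(B)-Cw$. On the other hand, $\sigma(2B)^2=4\sigma(B)^2-\Var(X-X')$. Hence, for some $c_0\in(0,1)$,
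\[
\sigma(2B)\leqslant\max\{2^{1-c_0}\sigma(B),\,Cw\}\qquad\text{for all }B\geqslant1 .
\]
Iterating gives $\sigma(2^jB)\leqslant C2^{j(1-c_0)}(\sigma(B)+w)$. Now write $N=qB+r$ with $0\leqslant r<B$, and expand $q$ in base $2$. The result follows because $\sigma$ is subadditive and $\sigma(r)\leqslant\|\Sigma_B\|_{L^2}$.
\end{proof}

\subsection{Drift and equidistribution}

As in \cite{RW}, Kingman's theorem determines the typical length of the cocycle, and the shadow lemma then controls the probability of each of its values.

\begin{corollary}\label{cor:drift}
There is $\kappa\in[1,\infty)$ such that $|\sfc_t|/t\to\kappa$ almost surely as $t\to\infty$.
\end{corollary}

\begin{proof}
Lemma \ref{lem:variance} with $B=1$ shows that Birkhoff averages of cylinder functions converge in $L^2$ to constants. So the stationary sequence $(\sfc_1\circ\Phi^t)_t$ is ergodic. The sequence $|\sfc_t|\geqslant t$ is subadditive and integrable, and Kingman's theorem applies.
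\end{proof}

For large $N$, set $L=(1-\ep)h^{-1}\log N$. Given integers $0<k_1<\dots<k_r\leqslant h^{-1}\log N$, consider the tuple $\Theta=(\sfc_{k_1},\dots,\sfc_{k_r})$. Let $P$ be its law, and let
\[
\widehat P=\frac1N\sum_{t=0}^{N-1}\delta_{\Theta\circ\Phi^t},\qquad
\Delta_N(\Theta)=\sum_{\mathbf g\in\Gamma^r,\ |g_r|\leqslant L}\big|\widehat P(\mathbf g)-P(\mathbf g)\big| .
\]
Since $\widehat P$ and $P$ are probability measures,
\begin{equation}\label{eq:TV}
\|\widehat P-P\|\leqslant2\Delta_N(\Theta)+2\,\fm(|\sfc_{k_r}|>L).
\end{equation}

\begin{proposition}\label{prop:equi}
There is $c>0$ such that, for each fixed $r$ and all large $N$, every tuple $\Theta$ as above satisfies $\E\Delta_N(\Theta)\leqslant N^{-c}$.
\end{proposition}

\begin{proof}
Fix $\mathbf g$ with $P(\mathbf g)>0$ and $|g_r|\leqslant L$. Write $g=g_r$, $k=k_r$, $p=e^{-h|g|}$ and $B=\lceil N^{1-\ep}\rceil$, so that $Bp\geqslant1$. Let $f$ be the indicator of $\{\Theta=\mathbf g\}$. On this event $\eta\in O(g)$, so $\E f\leqslant Cp$ by \eqref{eq:shadow} and \eqref{eq:lambdabounds}.

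Suppose that $f=f\circ\Phi^t=1$ with $k<t<B$, and put $z=\sfc_k^{-1}\sfc_t$. Then $e<g<gz<gzg$ are returns. By \eqref{eq:aligned},
\[
\eta\in O(gzg),\qquad |gzg|\geqslant2|g|+|z|-C,\qquad |z|\leqslant|\sfc_B|+C.
\]
Distinct values of $t$ give distinct $z$. Using \eqref{eq:growth}, \eqref{eq:shadow} and Lemma \ref{lem:basic}(3), we get
\[
\sum_{k<t<B}\E[f\cdot f\circ\Phi^t]\leqslant Cp^2\sum_{|z|\leqslant C_1B+C}e^{-h|z|}+Be^{-B}\leqslant CBp^2 .
\]
The terms with $0\leqslant t\leqslant k$ sum to at most $Ckp$. Hence $\E\Sigma_B^2\leqslant CB(kp+Bp^2)\leqslant Ck(Bp)^2$. Lemma \ref{lem:variance} now gives
\[
\E\big|\widehat P(\mathbf g)-P(\mathbf g)\big|\leqslant\sigma(N)/N\leqslant Ck\,N^{-\ep c_0}\,e^{-h|g|}.
\]
The entries of $\mathbf g$ lie within bounded distance of a rough geodesic from $e$ to $g$. So each $g$ arises from at most $(CL)^{r-1}$ tuples. Also $\sum_{|g|\leqslant L}e^{-h|g|}\leqslant CL$. Summing proves the proposition with $c=\ep c_0/2$.
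\end{proof}

\section{The upper bound}\label{sec:upper}

We first prove a deterministic statement about sequences in an arbitrary group, and then verify its hypothesis for the return cocycle.

\subsection{A framework theorem for filling by tripods}

\begin{theorem}\label{thm:framework}
Let $(x_t)_{t\in\Z}$ be a sequence in a group, $\Kc$ a non-empty finite set of positive integers, $N\geqslant1$ and $\delta>0$. Let $(t,k,k')$ be uniform on $\{0,\dots,N-1\}\times\Kc\times\Kc$. Assume the following.
\begin{enumerate}
\item $\max\Kc\leqslant\delta N$.
\item The law $\widehat\pi$ of $(x_t^{-1}x_{t-k},\,x_t^{-1}x_{t+k'})$ satisfies $\|\widehat\pi-\mu\otimes\mu\|\leqslant\delta$ for some symmetric discrete probability measure $\mu$.
\end{enumerate}
Then every odd function $\psi$ of defect at most $1$ satisfies
\[
\Big|\E\big[\psi(x_{t+k})-\psi(x_t)-\psi(x_t^{-1}x_{t+k})\big]\Big|\leqslant\frac13+11\delta .
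\]
\end{theorem}

\begin{proof}
For integers $s,t$, put $\beta(s,t)=\psi(x_sx_t^{-1})-\psi(x_s)+\psi(x_t)$. Then $|\beta|\leqslant1$ and $\beta(t,s)=-\beta(s,t)$. Moreover,
\begin{equation}\label{eq:triangle}
|\beta(t_1,t_2)+\beta(t_2,t_3)+\beta(t_3,t_1)|\leqslant1,
\end{equation}
since this is the sum of the values of $\psi$ at three elements with trivial product.

An \emph{edge} is a pair of integers $a=(a^-,a^+)$, and its \emph{label} is $g(a)=x_{a^-}^{-1}x_{a^+}$. Put
\[
\gamma(a)=\psi(x_{a^+})-\psi(x_{a^-})-\psi(g(a)),
\]
so that $|\gamma|\leqslant1$. If $g(b)=g(a)^{-1}$, then $x_{a^-}x_{b^+}^{-1}=x_{a^+}x_{b^-}^{-1}$, and therefore
\begin{equation}\label{eq:edge}
\beta(a^-,b^+)+\beta(b^-,a^+)=\gamma(a)+\gamma(b).
\end{equation}
Let $U$ be the law of the edge $(t,t+k)$. We must bound $\int\gamma\,dU$. The law $\widehat\mu$ of its label satisfies $\|\widehat\mu-\mu\|\leqslant\delta$. Let $U_g$ be $U$ conditioned on the label $g$, chosen arbitrarily if $\widehat\mu(g)=0$.

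Call a triple $(t,k,k')$ a \emph{corner}, labelled by the pair in (2). We construct a random tripod. Sample $g_1,g_2,g_3$ independently from $\mu$. Then, independently for each $i\in\Z/3$, choose a corner $(t_i,k_i,k_i')$ uniformly among those labelled $(g_i,g_{i+1})$, or among all corners if there is none. Cyclic symmetry and \eqref{eq:triangle} give
\begin{equation}\label{eq:third}
|\E\beta(t_1,t_2)|\leqslant1/3 .
\end{equation}

Consider the edges $a=(t_1,t_1+k_1')$ and $b=(t_2-k_2,t_2)$, so that $\beta(t_1,t_2)=\beta(a^-,b^+)$. By (2), the joint law of $(g_i,g_{i+1})$ and the $i$-th corner is within $\delta$ of the joint law of the label of a uniform corner and that corner. Hence the law of $(g_2,a)$ is within $2\delta$ of $\sum_g\mu(g)\,\delta_g\otimes U_g$. By (1), the law of $(t-k,t)$ is within $2\delta$ of $U$. So the law of $(g_2^{-1},b)$ is within $4\delta$ of the same measure.

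The edges $a$ and $b$ are independent given $g_2$. It follows that the law of $(a,b)$ is within $6\delta$ of
\[
J=\sum_g\mu(g)\,U_g\otimes U_{g^{-1}} .
\]
Since $\mu$ is symmetric, $J$ is invariant under exchanging the two edges. Its marginals are within $\delta$ of $U$, and \eqref{eq:edge} holds outside a set of $J$-measure at most $2\delta$. Integrating \eqref{eq:edge} gives
\[
\left|\int\beta(a^-,b^+)\,dJ-\int\gamma\,dU\right|\leqslant5\delta .
\]
Together with \eqref{eq:third}, this proves the theorem.
\end{proof}

\subsection{Filling the return cocycle}

We go back to the setting of Section \ref{sec:return}.

\begin{proposition}\label{prop:returns}
There is $c\in(0,1)$ such that, for all large $N$, with $\fm$-probability at least $1-N^{-c}$,
\[
F(\sfc_N)\leqslant(1+O(\ep))\,\frac{2h}{3}\,\frac{|\sfc_N|}{\log N}.
\]
\end{proposition}

\begin{proof}
Let $\Kc$, $\mu$ and $\pi$ be as in Lemma \ref{lem:indep}, with
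\[
k_0=\left\lfloor\frac{(1-2\ep)\log N}{2h\kappa}\right\rfloor .
\]
Let $k_*$ and $\bar k$ be the maximum and the mean of $\Kc$. Both are asymptotic to $k_0$. Corollary \ref{cor:drift} gives $\fm(|\sfc_{2k_*}|>L)=o(1)$.

Below we use $O(\log N)$ non-negative random variables, each with expectation at most a fixed negative power of $N$. By Markov's inequality, they are all $o(1)$ outside an event of probability $N^{-c}$. By Lemma \ref{lem:basic}(3), we may also assume that
\begin{equation}\label{eq:ends}
|\sfc_{k_*}|\leqslant C_1k_*\quad\text{and}\quad|\sfc_N^{-1}\sfc_{N+k_*}|\leqslant C_1k_* .
\end{equation}
We write $\operatorname{Av}$ for the average over $0\leqslant t<N$ and $k\in\Kc$.

\medskip\noindent\textbf{(1) Consecutive pairs.}
Apply Proposition \ref{prop:equi} and \eqref{eq:TV} to $(\sfc_k,\sfc_{k+k'})$ for all $k,k'\in\Kc$. Shifting the range of $t$ by $k$ costs $o(1)$. So the measure $\widehat\pi$ associated with $x_t=\sfc_t(v)$ is within $o(1)$ of $\pi$. By Lemma \ref{lem:indep}, Theorem \ref{thm:framework} applies with $\delta=4\ep$.

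\medskip\noindent\textbf{(2) Cancellation of increments.}
We claim that
\begin{equation}\label{eq:cancel}
\sup_{\psi\in\Qc}\big|\operatorname{Av}\psi(\sfc_k\circ\Phi^t)\big|=o(1).
\end{equation}
By Lemma \ref{lem:basic}(2), $\E\psi(\sfc_j)=0$ for all $j$. Since $\psi$ is unbounded, we split $\sfc_k$ into shorter pieces. Fix a large integer $M$. For $k\in\Kc$ and $0\leqslant i\leqslant M$, put $l_i=\lfloor ik/M\rfloor$, and let $\Theta=(\sfc_{l_1},\dots,\sfc_{l_M})$. Then
\[
\psi(\sfc_k)=\sum_{i=1}^M\psi(\sfc_{l_i-l_{i-1}}\circ\Phi^{l_{i-1}})+\rho_\psi(\Theta),
\]
where $|\rho_\psi|\leqslant M$ and $\E\rho_\psi(\Theta)=0$. By Proposition \ref{prop:equi} and \eqref{eq:TV}, the empirical average of $\rho_\psi(\Theta)$ is $o(1)$, uniformly in $\psi$.

Now let $j=l_i-l_{i-1}$, so that $j\leqslant L/M+1$. Let $P$ be the law of $\sfc_j$, and $\widehat P$ the empirical law of $\sfc_j\circ\Phi^{l_{i-1}}$. By Lemma \ref{lem:F}, for every $\psi\in\Qc$ the empirical average of the $i$-th summand is bounded in absolute value by
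\[
C\sum_g(1+|g|)\,|\widehat P(g)-P(g)| .
\]
By Proposition \ref{prop:equi} and Lemma \ref{lem:basic}(3), the expectation of this quantity is at most
\[
CL\,N^{-c}+C\,\E\big[(1+|\sfc_j|)\mathbf 1_{|\sfc_j|>L}\big]\leqslant CL\,N^{-c}+C^{j+1}e^{-\theta L/2}.
\]
If $M$ is large enough, independently of $N$, this is bounded by a negative power of $N$. This proves \eqref{eq:cancel}.

\medskip\noindent\textbf{(3) Telescoping.}
By \eqref{eq:ends} and Lemma \ref{lem:F}, uniformly for $\psi\in\Qc$,
\[
\operatorname{Av}\big[\psi(\sfc_{t+k})-\psi(\sfc_t)\big]=\frac{\bar k}{N}\,\psi(\sfc_N)+o(1).
\]
Steps (1) and (2) therefore give
\[
F(\sfc_N)\leqslant(1+O(\ep))\frac{N}{3k_0}\leqslant(1+O(\ep))\frac{2h}{3}\,\frac{\kappa N}{\log N}.
\]

It remains to compare $\kappa N$ with $|\sfc_N|$ on the same event. By Step (1) and Corollary \ref{cor:drift}, a proportion $1-O(\ep)$ of the pairs $(t,k)$ satisfy $|\sfc_t^{-1}\sfc_{t+k}|\geqslant(1-\ep)\kappa k_0$. Telescoping again and using \eqref{eq:aligned}, we get
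\[
\frac{\bar k}{N}|\sfc_N|+o(1)=\operatorname{Av}\big[|\sfc_{t+k}|-|\sfc_t|\big]\geqslant(1-O(\ep))\kappa k_0-C_* .
\]
Hence $|\sfc_N|\geqslant(1-O(\ep))\kappa N$, which finishes the proof.
\end{proof}

\subsection{From returns to spheres}

\begin{proposition}\label{prop:upper}
For all large $n$, all but at most $\exp(hn-n^{\ep/2})$ elements $g\in S_n$ satisfy
\begin{equation}\label{eq:upper}
F(g)\leqslant(1+O(\ep))\,\frac{2h}{3}\,\frac{n}{\log n}.
\end{equation}
\end{proposition}

\begin{proof}
We first obtain a polynomial saving. Let $c$ be as in Proposition \ref{prop:returns}, and let $q=\lceil n^{1-c/2}\rceil$. Outside an event of probability $Cn^{-c/2}$, the following hold.
\begin{itemize}
\item The conclusion of Proposition \ref{prop:returns} holds for every multiple $N$ of $q$ in $[n/C_1,2n]$.
\item $|\sfc_N^{-1}\sfc_{N+q}|\leqslant C_1q$ for every multiple $N$ of $q$ in $[0,2n]$.
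\end{itemize}
Let $N$ be the first positive multiple of $q$ with $|\sfc_N|\geqslant n$. Then $n/C_1\leqslant N\leqslant2n$ and $|\sfc_N|\leqslant n+C_1q$. Every $g\in S_n$ with $\eta\in O(g)$ is within $Cq$ of $\sfc_N$, so it satisfies \eqref{eq:upper} by Lemma \ref{lem:F}.

Let $\mathcal B_n$ be the set of $g\in S_n$ violating this instance of \eqref{eq:upper}. The law of $\eta$ is comparable to $\nu$, and the shadows have bounded multiplicity. So \eqref{eq:shadow} yields
\[
\#\mathcal B_n\leqslant Cn^{-c/2}e^{hn}.
\]

To improve this, cut $[0,n]$ into $M=\lfloor n^\ep\rfloor$ blocks of length $b$ or $b+1$, where $b=\lfloor n/M\rfloor$. A block is \emph{bad} for $g\in S_n$ if the increment of $g$ over it lies in $\bigcup_j\mathcal B_j$. Suppose that $y\geqslant1$ specified blocks are bad. Then $g$ is a product of $y$ bad increments and at most $y+1$ further increments, whose lengths are prescribed up to $C_0$. By \eqref{eq:growth}, there are at most $(Cb^{-c/2})^ye^{hn}$ such $g$.

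Take $y=\lceil M/(\log n)^2\rceil$. The number of $g$ with at least $y$ bad blocks is at most
\[
\binom My(Cb^{-c/2})^ye^{hn}\leqslant\big(C(\log n)^2b^{-c/2}\big)^ye^{hn}\leqslant\exp(hn-n^{\ep/2}).
\]
For every other $g$, Lemma \ref{lem:F} gives
\[
F(g)\leqslant(1+O(\ep))\frac{2h}{3}\,\frac{Mb}{\log b}+Cyb+M .
\]
Since $\log b\sim(1-\ep)\log n$, this is \eqref{eq:upper} with a larger absolute constant.
\end{proof}

\section{The lower bound}\label{sec:lower}

This section is independent of Sections \ref{sec:return} and \ref{sec:upper}. Let $n$ be large, and let $g\in S_n$ have rough geodesic $p_0,\dots,p_n$. Two integer intervals $I=[i,i+l]$ and $J=[j-l,j]$ in $[0,n]$ form a \emph{match of length $l$} if there is $z\in\Gamma$ with
\[
d(p_{i+t},\,zp_{j-t})\leqslant C_2\qquad\text{for }0\leqslant t\leqslant l .
\]
The constant $C_2$ depends only on $(\Gamma,d)$ and is fixed in Proposition \ref{prop:surface}. Being a match is symmetric in $I$ and $J$. Restricting $t$ to a subinterval gives another match, which we call a \emph{submatch}.

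\subsection{From surfaces to matches}

Let $\Sigma$ be a compact oriented surface of genus $G\geqslant1$ with one boundary component, divided by $m$ vertices into $m$ boundary edges. An \emph{arc} is a properly embedded arc in $\Sigma$ avoiding the vertices. It is \emph{essential} if it does not cut off a disc without vertices.

A maximal family of disjoint, pairwise non-isotopic essential arcs cuts $\Sigma$ into hexagons and $m$ discs, each containing one vertex. The sides of a hexagon lie alternately on arcs and on $\partial\Sigma$. An Euler characteristic count shows that there are
\[
T=4G+m-2
\]
hexagons and $(3T+m)/2$ arcs.

\begin{proposition}\label{prop:surface}
There are constants $C_2$ and $C$, depending only on $(\Gamma,d)$, with the following property. Suppose that $g^m$ is a product of $G\geqslant1$ commutators. Then there is a maximal family of arcs in $\Sigma$, and an integer interval in $[0,n]$ (possibly a point) attached to each end of each arc, such that:
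\begin{enumerate}
\item along each boundary edge, the intervals of the successive ends tile $[0,n]$ in order;
\item the two intervals of an arc $a$ contain, respectively, the two intervals of a match, whose length we denote by $\ell(a)\geqslant0$;
\item $2\sum_a\ell(a)\geqslant mn-CT$.
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{(1) Points on segments.}
Let $d_0$ be the metric from \eqref{eq:strong}. For $x,y\in\Gamma$ and $0\leqslant t\leqslant d_0(x,y)$, define a function on $\Gamma$ by
\begin{align*}
f_{x,y,t}(w)&=\max\{d_0(w,x)-t,\ d_0(w,y)-d_0(x,y)+t\}\\
&=d_0(w,x)+t-2\min\{t,\langle w|y\rangle_x\}.
\end{align*}
The first expression shows that $f_{x,y,t}=f_{y,x,d_0(x,y)-t}$. By \eqref{eq:strong}, the number $\max\{e^{-t},e^{-\langle w|y\rangle_x}\}$ changes by at most $e^{-\langle y|y'\rangle_x}$ when $y$ is replaced by $y'$. Taking logarithms, we obtain
\begin{equation}\label{eq:contract}
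\|f_{x,y,t}-f_{x,y',t}\|_\infty\leqslant2e^{t-\langle y|y'\rangle_x}\qquad\text{for }0\leqslant t\leqslant\langle y|y'\rangle_x .
\end{equation}

The path $(p_i)$ is a uniform quasi-geodesic for $d_0$. Let $\tau(t)$ be the least $i$ with $d_0(e,p_i)\geqslant t$, except that $\tau(d_0(e,g))=n$. The map $\tau$ is non-decreasing. By the Morse lemma and hyperbolicity,
\begin{equation}\label{eq:tau}
|\tau(t)-\tau(t')|\leqslant C|t-t'|+C,\qquad\|f_{e,g,t}-d_0(\cdot,p_{\tau(t)})\|_\infty\leqslant C .
\end{equation}

\medskip\noindent\textbf{(2) Leaves.}
The expression of $g^m$ as a product of commutators gives a triangulation of $\Sigma$ with the given vertices and $T$ triangles. Its oriented edges are labelled by elements of $\Gamma$, the boundary edges are labelled $g$, and the product around each triangle is trivial. Thus the vertices of the universal cover map equivariantly to $\Gamma$. Give each edge the $d_0$-length of its label.

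Consider a triangle whose vertices map to $x,y,y'$. For $0<t<\langle y|y'\rangle_x$, join the two points at distance $t$ from $x$ on the sides through $x$ by a segment, and give it the \emph{cost} $2e^{t-\langle y|y'\rangle_x}$. Do this at all three vertices of every triangle, with disjoint segments. The segments concatenate into \emph{leaves}.

Following a leaf across one triangle defines an injective piecewise isometry on the set of transversely oriented points of edges. This set has finite measure. Inward-pointing boundary points are not in the image, so the successive images of the set of such points are disjoint. It follows that almost every leaf starting on $\partial\Sigma$ ends on $\partial\Sigma$. From now on we consider only these leaves.

The costs at one vertex of one triangle have integral at most $2$, and each segment is traversed at most once in each direction. So the integral over $\partial\Sigma$ of the total cost of the leaf is at most $12T$. Call a leaf \emph{good} if its total cost is at most $1$. The endpoints of the other leaves have measure at most $12T$.

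\medskip\noindent\textbf{(3) Arcs.}
Each leaf is a normal arc for the triangulation, hence essential. Indeed, if it cut off a disc without vertices, an outermost bigon in that disc would give a segment joining a side of a triangle to itself.

The leaves are disjoint, so they fall into finitely many isotopy classes. Two leaves of one class cobound a rectangle without vertices, and every leaf in that rectangle belongs to the class. Thus, up to null sets, the endpoints of the leaves in a class fill two intervals. The leaves pair these intervals isometrically, and they reverse orientation because $\Sigma$ is oriented. Together, the intervals of all classes tile the boundary edges.

Choose one leaf from each class and complete this collection to a maximal family of arcs. Attach to each end of a new arc the one-point interval at the corresponding junction of the tiling. Applying $\tau$ to the endpoints of all intervals gives property (1).

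\medskip\noindent\textbf{(4) Matches.}
A leaf joins a parameter $t$ on one boundary edge to a parameter $t'$ on another, possibly the same. Lift it so that the vertices of these edges map to $(e,g)$ and $(z,zg)$. The element $z$ depends only on the class of the leaf and the direction in which it is traversed. If the leaf is good, \eqref{eq:contract} gives $\|f_{e,g,t}-f_{z,zg,t'}\|_\infty\leqslant1$. By \eqref{eq:tau}, this implies $d(p_{\tau(t)},zp_{\tau(t')})\leqslant C$.

In each class that contains good leaves, take good leaves with $t$ within $1$ of the infimum and of the supremum of the good parameters. They bound two rough geodesic segments with nearby endpoints and opposite orientations. After trimming a bounded amount, these form a match for a uniform constant $C_2$. Put $\ell(a)=0$ for all other arcs.

By \eqref{eq:tau}, the part of the two intervals of $a$ outside its match has length at most $C(1+s_a)$. Here $s_a$ is the measure of the endpoints of the leaves in the class of $a$ that are not good. There are at most $2T$ arcs, and $\sum_as_a\leqslant12T$. This proves (3).
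\end{proof}

\subsection{Matches in a typical element}

Two intervals \emph{overlap} if their interiors meet. A sequence of matches $(I_1,J_1),\dots,(I_s,J_s)$ of positive lengths is \emph{triangular} if $J_b$ overlaps neither $I_a$ for $a\leqslant b$ nor $J_a$ for $a<b$. We call $I_a$ the \emph{source} and $J_a$ the \emph{target} of the $a$-th match.

\begin{lemma}\label{lem:triangular}
Fix intervals $I_1,J_1,\dots,I_s,J_s$ with $s\geqslant1$. The number of $g\in S_n$ for which they form a triangular sequence of matches is at most $C^s\exp\big(hn-h\sum_a|J_a|\big)$.
\end{lemma}

\begin{proof}
First choose the increments over the at most $s+1$ intervals complementary to the targets. By \eqref{eq:growth}, there are at most $C^{s+1}\exp(hn-h\sum_a|J_a|)$ choices.

Suppose the increments over $J_1,\dots,J_{a-1}$ have also been chosen. The source $I_a$ lies in one of the intervals complementary to $J_a,\dots,J_s$, and the increment over that interval is known. Rough geodesics with the same endpoints stay synchronously close. So there are boundedly many possibilities for the increment over $I_a$, and hence for the increment over $J_a$. After $s$ steps, $g$ is determined.
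\end{proof}

Fix a small $\delta>0$, and put
\[
\Lambda=h^{-1}\log n,\qquad Q=\lceil1/\delta\rceil .
\]
Partition $\{0,\dots,n\}$ into \emph{cells}, each consisting of between $\Lambda^4$ and $2\Lambda^4$ consecutive integers. Consider a triangular sequence of at most $2Q$ matches, each of whose intervals lies in a cell. We call it \emph{dense} if it uses $q$ cells altogether and has total length $\sum_a|J_a|>(q-1+\delta)\Lambda$.

The next lemma is an instance of the disjointness argument of Erd\H{o}s--Tetali \cite{ET}.

\begin{lemma}\label{lem:rare}
For large $n$, all but at most $\exp(hn-n^{1/2})$ elements $g\in S_n$ have the following property. There is a set of at most $Cn^{1-\delta/2}$ cells, called \emph{rare}, such that every dense sequence uses a rare cell.
\end{lemma}

\begin{proof}
For each $q\leqslant4Q$, there are at most $n^q\Lambda^C$ choices of intervals for a dense sequence using $q$ cells. Give such a choice the weight $C^s\exp(-h\sum_a|J_a|)$ from Lemma \ref{lem:triangular}. This weight is at most $C^{2Q}n^{-(q-1+\delta)}$. So for large $n$ the sum of all weights is at most $A=n^{1-\delta/2}$.

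A concatenation of triangular sequences using disjoint sets of cells is triangular. Let $y=\lceil8A\rceil$. By Lemma \ref{lem:triangular}, the number of $g$ having $y$ dense sequences with pairwise disjoint sets of cells is at most $e^{hn}A^y/y!\leqslant e^{hn-y}$. For any other $g$, take a maximal family of dense sequences with disjoint sets of cells, and declare its cells rare.
\end{proof}

For the rest of the section, $g$ has the property in Lemma \ref{lem:rare}. A unit interval $[i,i+1]$ is \emph{marked} if it meets a rare cell or joins two cells. For large $n$ there are at most $2n/\Lambda^4$ marked unit intervals. A match is \emph{clean} if its two intervals contain no marked unit interval. Thus:
\begin{equation}\label{eq:sparse}
\parbox{0.82\textwidth}{a triangular sequence of at most $2Q$ clean matches, all contained in $q$ cells, has total length at most $(q-1+\delta)\Lambda$.}
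\end{equation}
When applying \eqref{eq:sparse}, we tacitly discard matches of length zero. A clean match of length $l$ satisfies
\begin{equation}\label{eq:single}
l\leqslant(1+\delta)\Lambda,\qquad\text{and}\qquad l\leqslant3\delta\Lambda\ \text{ if both intervals lie in one cell.}
\end{equation}
If the intervals lie in different cells, this is immediate from \eqref{eq:sparse}. If they lie in one cell, the first half of the earlier interval and the last half of the later one form a non-overlapping submatch of length $\lfloor l/2\rfloor$. We apply \eqref{eq:sparse} to it with $q=1$.

\subsection{Combs}

\begin{proposition}\label{prop:lower}
For large $n$, every $g\in S_n\cap[\Gamma,\Gamma]$ with the property in Lemma \ref{lem:rare} satisfies
\[
\scl(g)\geqslant(1-O(\delta))\,\frac h6\,\frac{n}{\log n}.
\]
\end{proposition}

\begin{proof}
Suppose that $g^m$ is a product of $G\geqslant1$ commutators, and apply Proposition \ref{prop:surface}.

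\medskip\noindent\textbf{(1) Discarding arcs.}
Call an arc \emph{dirty} if it cuts off one of the $m$ vertex discs, or if one of its two intervals contains a marked unit interval. Otherwise call it \emph{clean}. There are at most $3mn/\Lambda^4$ dirty arcs.

By \eqref{eq:single}, every submatch of length $\lceil2\Lambda\rceil$ contains a marked unit interval. So an arc $a$ whose intervals contain $k$ marked unit intervals has $\ell(a)\leqslant(k+1)\lceil2\Lambda\rceil$. The dirty arcs therefore have total length at most $Cmn/\Lambda^3$. We reset $\ell(a)=0$ on dirty arcs. Now $\ell(a)\leqslant(1+\delta)\Lambda$ for every arc.

\medskip\noindent\textbf{(2) Handles and teeth.}
Number the ends of arcs cyclically along $\partial\Sigma$, and let $a_j$ be the arc containing the $j$-th end. The ends $j$ and $j+1$ are separated either by a vertex or by a side of a hexagon. In the second case, let $t_j$ be the arc on the opposite side of that hexagon. Put
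\[
w_j=\ell(t_{j-1})+\ell(a_j)
\]
if $t_{j-1}$ is defined, and $w_j=0$ otherwise. Each hexagon contributes twice the total length of its three arcs to $\sum_jw_j$. Each clean arc has a hexagon on both sides. Hence
\begin{equation}\label{eq:total}
\sum_jw_j=4\sum_a\ell(a)\geqslant2mn-CT-Cmn/\Lambda^3 .
\end{equation}

An index $j$ is \emph{regular} if $t_{j-1}$ and $t_j$ are defined and $t_{j-1},a_j,t_j$ are clean. There are at most $3T$ regular indices, and between $1$ and $Cmn/\Lambda^4$ irregular ones.

Consider a maximal run of consecutive regular indices. The intervals of its ends form one interval containing no marked unit interval. So they lie in a single cell $H$, the \emph{handle}. For $j$ in the run, the other end of $a_j$ lies on $\partial\Sigma$ between an end of $t_j$ and an end of $t_{j-1}$. The intervals of these three consecutive ends do not overlap, and their union $V_j$ lies in a single cell. If $j+1$ is also in the run, the \emph{tooth} $t_j$ has one of its intervals in $V_j$ and the other in $V_{j+1}$.

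Call $j$ \emph{near} if $V_j$ lies in $H$, and \emph{far} otherwise. By \eqref{eq:single}, $\ell(a_j)\leqslant3\delta\Lambda$ for near $j$.

\medskip\noindent\textbf{(3) Short combs.}
Renumber so that $1,\dots,r$ are consecutive far indices of the run, with $0\leqslant r\leqslant Q$. We claim that
\begin{equation}\label{eq:comb1}
w_1+\dots+w_r\leqslant(1+8\delta)(r+1)\Lambda .
\end{equation}
We also claim that, if $0$ and $r+1$ are near indices of the run, then
\begin{equation}\label{eq:comb2}
w_1+\dots+w_{r+1}\leqslant(1+8\delta)(r+1)\Lambda .
\end{equation}

Call $j\in\{1,\dots,r\}$ \emph{new} if the cell of $V_j$ contains none of $V_1,\dots,V_{j-1}$, and \emph{old} otherwise. Let $q$ be the number of new indices. Form a sequence $\mathcal S$ of matches as follows.
\begin{itemize}
\item First list the matches of $t_{j-1}$ for the new $j\geqslant2$, in increasing order, with target in $V_j$.
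\item Then list the matches of $a_1,\dots,a_r$, with targets in $H$.
\end{itemize}
Each target of the first kind lies in a cell that has not been used before. The targets of the second kind do not overlap each other, and no other interval of $\mathcal S$ lies in $H$. So $\mathcal S$ is triangular, and by \eqref{eq:sparse} its total length is at most $(q+\delta)\Lambda$. The terms of $w_1+\dots+w_r$ missing from $\mathcal S$ are the lengths of $t_0$ and of $r-q$ further teeth. Now \eqref{eq:single} gives \eqref{eq:comb1}.

For \eqref{eq:comb2}, suppose first that $q=r$. List the matches of $t_0,a_1,t_1,a_2,\dots,t_{r-1},a_r$, where $t_{j-1}$ and $a_j$ have their targets in $V_j$. Their sources lie in $H$ or in $V_{j-1}$, and $V_0$ lies in $H$. So this sequence is triangular and lies in $r+1$ cells. Its total length is at most $(r+\delta)\Lambda$. Adding $\ell(t_r)\leqslant(1+\delta)\Lambda$ and $\ell(a_{r+1})\leqslant3\delta\Lambda$ gives \eqref{eq:comb2}.

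Suppose now that $q<r$, and let $i\geqslant2$ be the first old index. If $V_i$ and $V_{i-1}$ lie in the same cell, then $\ell(t_{i-1})\leqslant3\delta\Lambda$. Otherwise, insert the match of $t_{i-1}$ into $\mathcal S$ directly after those of $t_1,\dots,t_{i-2}$, with its source in $V_i$ and its target in $V_{i-1}$. The sequence remains triangular, for the following reasons.
\begin{itemize}
\item The inserted source and all earlier sources lie in the cells of $V_1,\dots,V_{i-2}$, so they miss the inserted target.
\item The only earlier target that can lie in the cell of $V_{i-1}$ belongs to $t_{i-2}$, and it occupies a different part of $V_{i-1}$.
\item All later targets lie in $H$, or in cells containing none of $V_1,\dots,V_i$.
\end{itemize}
In both cases, $\mathcal S$ and $t_{i-1}$ together have length at most $(q+4\delta)\Lambda$. The remaining terms of \eqref{eq:comb2} are the lengths of $t_0$, of $t_r$, of $r-q-1$ further teeth, and of $a_{r+1}$. They sum to at most $(r-q+1)(1+\delta)\Lambda+3\delta\Lambda$. This proves \eqref{eq:comb2}.

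\medskip\noindent\textbf{(4) Summation.}
Cut each run after every near index. To a piece that is neither first nor last in its run, and that has at most $Q$ far indices, apply \eqref{eq:comb2}. In every other piece, split the far indices into groups of $Q$ and one shorter group. Apply \eqref{eq:comb1} to each group, and use $w_j\leqslant3\Lambda$ for the near index. Since $1/Q\leqslant\delta$, a run of $k$ indices contributes at most $(1+O(\delta))k\Lambda+C\Lambda$.

The number of runs is at most the number of irregular indices. Therefore
\[
\sum_jw_j\leqslant(1+O(\delta))\,3T\Lambda+Cmn/\Lambda^3 .
\]
Comparing with \eqref{eq:total}, we find that $T/m\geqslant(1-O(\delta))\,2n/(3\Lambda)$ for large $n$, uniformly in $m$ and $G$. Since $T=4G+m-2$, this gives
\[
\frac Gm\geqslant(1-O(\delta))\frac{n}{6\Lambda}-\frac14 .
\]
Take $G=\max\{\cl(g^m),1\}$ and let $m\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
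By Proposition \ref{prop:upper} and Lemma \ref{lem:F}, all but $\exp(hn-n^{\ep/2})$ elements $g\in S_n\cap[\Gamma,\Gamma]$ satisfy $\scl(g)\leqslant(1+O(\ep))\,hn/(6\log n)$. By Lemma \ref{lem:rare} and Proposition \ref{prop:lower}, all but $\exp(hn-n^{1/2})$ of them satisfy $\scl(g)\geqslant(1-O(\delta))\,hn/(6\log n)$. The parameters $\ep$ and $\delta$ can be taken arbitrarily small.
\end{proof}

\section{Random elements, geodesics and walks}\label{sec:cor}

To deduce the corollaries, we need to know that the conditioning on homology costs only a power of $n$. Let $b=\dim H_1(\Gamma;\R)$. A ball of radius $n$ meets at most $Cn^b$ cosets of $[\Gamma,\Gamma]$.

\begin{proof}[Proof of Corollary \ref{cor:groups}]
It suffices to find $W$ such that, for large $n$,
\begin{equation}\label{eq:density}
\#\{g\in[\Gamma,\Gamma]:n-W\leqslant|g|\leqslant n\}\geqslant c\,n^{-b}e^{hn}.
\end{equation}
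The statement for annuli then follows from Theorem \ref{thm:main}. For balls we also discard the at most $Ce^{h(n-\sqrt n)}$ elements of length less than $n-\sqrt n$.

The subgroup $[\Gamma,\Gamma]$ is non-elementary. Choose elements $f_1,f_2,f_3$ of infinite order in it, with pairwise disjoint fixed point sets in $\partial\Gamma$. By hyperbolicity, there is $C_3$ such that for every $x\in\Gamma$ and $k\in\Z$, at most one $i$ has $(x|f_i^k)_e>C_3$. Fix a large $k$. For any $x,y\in\Gamma$ there is then an $i$ for which $e,\ x,\ xf_i^k,\ xf_i^ky^{-1}$ lie, in this order, within bounded distance of a rough geodesic.

Let $x,y$ range over an annulus of large fixed width, at a large fixed distance inside the sphere of radius $n/2$. By \eqref{eq:growth} and the Cauchy--Schwarz inequality, at least $cn^{-b}e^{hn}$ pairs have $x$ and $y$ in the same coset of $[\Gamma,\Gamma]$. The map $(x,y)\mapsto xf_i^ky^{-1}$ is boundedly many-to-one. It sends these pairs to elements of $[\Gamma,\Gamma]$ with length in $[n-W,n]$, for a constant $W$. This proves \eqref{eq:density}.

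Now suppose that $d$ is a word metric, and fix a sufficiently large $k'$. For each $g$ counted in \eqref{eq:density}, some $i$ has $(g^{\pm1}|f_i^{k'})_e\leqslant C_3$, and then $|f_i^{-k'}gf_i^{k'}|\geqslant n$. Conjugating by one generator at a time changes the length by at most $2$. So a conjugate of $g$ by an element of bounded length has length $n-1$ or $n$. Hence \eqref{eq:density} holds with $W=1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:geodesics}]
Let $\Gamma=\pi_1(M)$, and let $d$ be the orbit metric of a point in the universal cover. Then $d\in\Dc_\Gamma$ has growth rate $h$. The number of null-homologous closed geodesics of length at most $r$ is asymptotic to a positive multiple of $e^{hr}/r^{1+b/2}$; see \cite{PS} for constant curvature and \cite{KS,Sha} in general. So at least $c\,e^{hn}/n^{1+b/2}$ of them have length in $[n-\delta,n+\delta]$.

Each of these is represented by an element $g\in[\Gamma,\Gamma]$ with $\big||g|-n\big|\leqslant\delta+2\operatorname{diam}M$. Distinct geodesics give distinct elements, so Theorem \ref{thm:main} applies.
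\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:walks}]
Let $d$ be the Green metric, so that $e^{-|g|}$ is the probability that the walk ever visits $g$. By \cite{BHM1,BHM2}, $d$ belongs to $\Dc_\Gamma$, its growth rate is $1$, and $|w_n|/n\to h_\mu>0$ almost surely.

For each $\ep>0$, the probability that $\big||w_n|-h_\mu n\big|>\ep n$ decays exponentially. For upper deviations this follows from subadditivity and Hoeffding's inequality. For lower deviations it is Gou\"ezel's theorem for non-elementary random walks on hyperbolic spaces \cite{Gou}.

Since $\mathbb P(w_n=g)\leqslant e^{-|g|}$, the probability that $w_n$ lies in the exceptional subset of $S_j$ from Theorem \ref{thm:main} is at most $e^{-j^c}$. We sum this over $j$ within $\ep n+1$ of $h_\mu n$. Finally, for even $n$, symmetry and the Cauchy--Schwarz inequality in $\Gamma/[\Gamma,\Gamma]$ give $\mathbb P(w_n\in[\Gamma,\Gamma])\geqslant cn^{-b}$. Dividing by this probability completes the proof.
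\end{proof}

\end{document}
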